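\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Irreducibility in the Strong Maximal Rank Conjecture]{Irreducibility in the Strong Maximal Rank Conjecture\\ for Quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the linear series $g^r_d$ on a general curve of genus $g$ whose image lies on a quadric, in the range where the general series lies on none. For $r\ge4$ and $2(d-g)\ge r+2$, we prove that they form an irreducible and reduced locus, of the dimension predicted by the Strong Maximal Rank Conjecture. The locus is empty for $2(d-g)\le r$, so the description is complete in $\PP^4$ and in every $\PP^r$ with $r\ge4$ even. For odd $r$ one degree remains, where we obtain the dimension but not the irreducibility.
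\end{abstract}
\maketitle

\section{Introduction}

Let $C$ be a general complex curve of genus $g$. Brill--Noether theory answers three questions about the variety $G^r_d(C)$ of linear series. It is nonempty exactly when $\rho(g,r,d)=g-(r+1)(g-d+r)\ge0$, it is then smooth of dimension $\rho$, and it is irreducible once $\rho\ge1$; see \cite{ACGH,FL}. We ask the same three questions about series that satisfy a quadratic equation.

A series $\ell=(L,V)$ has a multiplication map
$$\nu(\ell):\Sym^2V\to H^0(C,L^2),$$
which has maximal rank for general $\ell$ by the Maximal Rank Theorem \cite{JP,Larson}. Let $Q^r_d(C)\subset G^r_d(C)$ be the determinantal scheme where this fails. The \textbf{Strong Maximal Rank Conjecture (SMRC)} of Aprodu and Farkas \cite{AF}, in the form studied by Robu \cite{Robu}, predicts that $Q^r_d(C)$ has the expected dimension. In the injective range $2d+1-g\ge\binom{r+2}2$, this dimension is
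$$\alpha(g,r,d)=(r-1)(d-g+1)-\binom{r+1}2 .$$
Robu settles the case $r=3$. For $r=4$, and in part of the range $r\ge5$, he constructs one component of dimension $\alpha(g,r,d)$. Our main result shows that there is no other.

\begin{theorem}[Irreducibility in the SMRC]\label{main}
Let $r\ge4$, $\rho(g,r,d)\ge0$ and $2d+1-g\ge\binom{r+2}2$. For a general curve $C$ of genus $g$, the scheme $Q^r_d(C)$ is

$\bullet$ empty if $2(d-g)\le r$,

$\bullet$ nonempty of pure dimension $\alpha(g,r,d)$ if $2(d-g)\ge r+1$, and

$\bullet$ irreducible and reduced if $2(d-g)\ge r+2$. In this case its general member lies on exactly one quadric, and that quadric is smooth.
\end{theorem}

The point of the theorem is its last item. The dimension count is established along the way, because the proof needs it. Irreducibility remains open for $r$ odd and $2(d-g)=r+1$; see Remark \ref{open}. In $\PP^4$ nothing is left over.

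\begin{corollary}[The case $r=4$]
Let $\rho(g,4,d)\ge0$ and $2d\ge g+14$. Then $Q^4_d(C)$ is empty for $d\le g+2$, and is an irreducible variety of dimension $3(d-g)-7$ for $d\ge g+3$.
\end{corollary}

From now on we set
$$n=r+1,\qquad \chi=d+1-g,\qquad \alpha_k=(k-2)\chi-\binom k2 .$$
Thus $\alpha_n=\alpha(g,r,d)$ in the injective range, and $\alpha_{k+1}-\alpha_k=\chi-k$. We also note that $\alpha_{2\chi-3}=2\chi-6$, $\alpha_{2\chi-2}=\chi-3$ and $\alpha_{2\chi-1}=-1$.

We deduce Theorem \ref{main} from a statement about the incidence scheme
$$\I^r_d(C)=\{(\ell,[q])\mid \ell\in G^r_d(C)\text{ and }0\ne q\in\ker\nu(\ell)\},$$
which holds in the surjective range as well. This scheme is cut out by $2d+1-g$ equations in a projective bundle over $G^r_d(C)$, so each of its components has dimension at least $\alpha_n$.

\begin{theorem}\label{incidence}
Let $r\ge4$ and $\rho(g,r,d)\ge0$, and let $C$ be general. Then $\I^r_d(C)$ is empty if $n\ge2\chi-1$, and is nonempty of pure dimension $\alpha_n$ otherwise. If $n\le2\chi-3$ and $\rho\ge1$, it is irreducible and generically smooth, and its general quadric is smooth.
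\end{theorem}

In the last case, the nondegenerate maps of degree $d$ from $C$ to a smooth quadric $Q\subset\PP^r$ therefore form an irreducible family modulo $\operatorname{Aut}(Q)$.

The proof is an induction on the genus through irreducible nodal curves. The induction controls every component that moves in $\Pic^d(C)$. The main work is to exclude components lying over a single line bundle. For this we need a bound valid for \emph{all} line bundles, together with information on the case of equality. Write $\nu(L)$ for the multiplication map of the complete series, and $\Sigma_k(C,L)\subset\PP\ker\nu(L)$ for the locus of quadrics of rank at most $k$.

\begin{theorem}\label{fixed}
Let $C$ be general and let $L\in\Pic^d(C)$ be arbitrary, with $h^0(C,L)=N=\chi+s$. If $\chi\le2$, then $\nu(L)$ is injective. For $\chi\ge3$ and $k\ge3$, put
$$\beta_k=\alpha_N-\binom{\chi-k+1}2\ \text{ if }k\le\chi,\qquad \beta_k=\alpha_N\ \text{ if }k>\chi .$$
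\begin{enumerate}
\item[(a)] If $\Sigma_k(C,L)$ is nonempty, then $\dim\Sigma_k(C,L)\le\beta_k$.
\item[(b)] The inequality is strict if $g\ge1$ and $4\le k\le\chi$.
\item[(c)] If $\chi<N\le2\chi-3$ and $g>Ns$, then $\dim\PP\ker\nu(L)<\alpha_N$.
\end{enumerate}
\end{theorem}

\section{Previous work on the Strong Maximal Rank Conjecture}

The closest earlier results are those of Robu and Lian. Robu \cite{Robu} proves that $Q^4_d(C)$ has a component of the expected dimension when $d\ge g+3$ and $2d\ge g+14$. He obtains such a component for $r\ge5$ when $d>g+r$ and $\alpha(g,r,d)\ge g$ in the injective range. Lian proves the following existence theorem.

\begin{theorem}[Lian \cite{Lian}]\label{lian}
Let $r\ge4$, let $Q\subset\PP^r$ be a smooth quadric, and let $C$ be general. A nondegenerate map $f:C\to Q$ of degree $d$ with $H^1(C,f^*T_Q)=0$ exists if and only if $\rho(g,r,d)\ge0$ and $d\ge g+\lfloor r/2\rfloor+1$.
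\end{theorem}

The second inequality is equivalent to $n\le2\chi-2$. We use this theorem for two things only: nonemptiness when $n=2\chi-2$, and the smoothness of the general quadric. Neither \cite{Robu} nor \cite{Lian} controls all components in general. Lian leaves open whether they all have the expected dimension, and whether obstructed maps exist in lower degree.

Statements about every linear series were obtained in the following cases, among others:

$\bullet$ injectivity for $d\le g+1$, by Teixidor i Bigas \cite{Teixidor}, which is the first assertion of Theorem \ref{fixed};

$\bullet$ injectivity for $(g,r,d)=(22,6,25)$ and $(23,6,26)$, in \cite{FJP,LOTZ2};

$\bullet$ surjectivity for $(g,r,d)=(13,5,16)$, in \cite{FJP13}.

\noindent For general $L$ with $h^1(C,L)\le1$, Kad{\i}k\"oyl\"u \cite{Kad} computes $\dim\Sigma_k(C,L)$. We refer to \cite[\S2]{Robu} for a longer list.

Our method has several sources. Following the vanishing order of a tensor along a chain goes back to Eisenbud and Harris \cite{EH}, and is applied to quadrics in \cite{Teixidor}. Counting the products of sections that pass a given order is the basic device of \cite{JP,LOTZ1,FJP}. The need to gain something from components on which the line bundle is free to move appears in \cite{FJP13}. Proving irreducibility by forcing every component to meet a well understood boundary is the strategy of Harris \cite{Harris}.

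\section{Quadrics along a Chain of Elliptic Curves}

In Sections 3--5 we write $V=H^0(C,L)$, $K=\ker\nu(L)$ and $\alpha=\alpha_N$. Elements of $K$ are called \emph{relations}. For two sets of $N$ integers, listed increasingly, $D\le D'$ means termwise inequality.

\subsection{The degeneration}
Fix an elliptic curve $E$ over $\Qb$, and points $t_1,\dots,t_g\in E(\CC)$ that are algebraically independent over $\Qb$. Form a chain of copies $E_1,\dots,E_g$ of $E$ by gluing $t_j\in E_j$ to $0\in E_{j+1}$. Choose a smoothing over $\CC[[\pi]]$, with sections $p_0$ through $0\in E_1$ and $p_\infty$ through $t_g\in E_g$, whose generic fibre is a generic two-pointed curve. Let $C$ be this fibre over the field of Puiseux series. Our assertions are constructible in moduli, so it suffices to prove them for $C$.

The points of $C$ that reduce to a node form an annulus. The residue discs of $p_0$ and $p_\infty$, punctured at these points, give two more. Call these annuli $A_0,\dots,A_g$, from left to right, and give each a coordinate $z$ with $|z|$ increasing to the right. For $g=0$ we take $C=\PP^1$ with the single annulus $\PP^1\setminus\{0,\infty\}$.

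Extend $L(-(\chi-1)p_\infty)$, which has degree $g$, to a line bundle of degree one on each $E_j$, and trivialize it near the nodes and the two end points. A section of $L$ becomes a Laurent series on each $A_j$. Its exponents are $\ge0$ on $A_0$ and $\le\chi-1$ on $A_g$.

Each $E_j$, and each rational radius in an annulus, defines a component $Y$ of a semistable model, with a left point $P^-$ and a right point $P^+$. Reduction gives the following objects.

$\bullet$ The limit series $V_Y$. This is an $N$-dimensional space of sections with poles only at $P^\pm$. It consists of Laurent polynomials when $Y$ is rational.

$\bullet$ A space $K_Y\subset\Sym^2V_Y$ of relations on $Y$, of the same dimension as $K$.

$\bullet$ For $0\neq q\in K$, a nonzero $q_Y\in K_Y$, defined up to a scalar, of rank at most that of $q$. Every nonzero element of $K_Y$ arises in this way.

The logarithm of the Gauss norm of $q$, or of a generator of $\det V$ or $\det K$, is a convex piecewise linear function of $\log|z|$ with finitely many breaks. Away from these breaks, $V_Y$ is spanned by monomials, $K_Y=\bigoplus K_x$ is graded, and $q_Y$ is homogeneous. We call such a radius a \emph{cut}. At a cut, let $D$ be the set of exponents of $V_Y$. The relation $q$ has a \emph{level} $e$ and a \emph{leading term}
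$$q_Y=\lambda=\sum_{\{a,e-a\}}\lambda_a\,z^a\cdot z^{e-a},\qquad\text{where }\sum\lambda_a=0 .$$
The sum runs over unordered pairs in $D$, with repetition allowed. The pairs with $\lambda_a\neq0$ form the \emph{support} $S$, so $|S|\ge2$. These data are constant between consecutive breaks.

Superscripts $-$ and $+$ refer to cuts just left and just right of a component $Y$. Choose a basis $f_1,\dots,f_N$ of $V_Y$ adapted to the order filtrations at both $P^\pm$, and put $u_i=\ord_{P^-}f_i$ and $v_i=-\ord_{P^+}f_i$. Then $D^-=\{u_i\}$ and $D^+=\{v_i\}$. Among the products $f_i\cdot f_j$ occurring in $q_Y$, the least $u_i+u_j$ is $e^-$ and the greatest $v_i+v_j$ is $e^+$. The extremal products give $\lambda^\pm$. Likewise, $\bigoplus K^\pm_x$ are the graded spaces of the two filtrations of $K_Y$.

At the first and the last cut we have, respectively,
$$D\ge D_0:=\{0,\dots,N-1\}\quad\text{and}\quad D\le D_\infty:=\{-s,\dots,\chi-1\}.$$
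Equality holds if $p_0$, respectively $p_\infty$, is not a ramification point of $|L|$. Once $L$ is given, we can arrange this by moving the two points inside their residue discs.

Exchanging $p_0$ and $p_\infty$ replaces an exponent $a$ by $a^*=\chi-1-a$, and a level $x$ by $2\chi-2-x$. We call this symmetry \emph{reflection}.

\subsection{Crossing a component}
Let $Y=E_j$ and $t=t_j$, and let $\OO(\xi)$ be the bundle of degree one on $Y$. Let $\sigma_a$ generate $H^0(\OO(\xi-aP^-+aP^+))$. It vanishes at the point $\xi+at$. We say that $Y$ is \emph{special of index $c$} if $\xi=(1-c)t$.

If $Y$ is not special, then $\sigma_a$ has $(u,v)=(a,a)$, and these sections form an adapted basis of all sections with poles at $P^\pm$. If $Y$ is special, the $\sigma_a$ with $a\ne c-1,c$ still have $(u,v)=(a,a)$. The section $\sigma_*:=\sigma_{c-1}=\sigma_c$ has $(u,v)=(c,c-1)$, and one more section $\sigma_{**}$, with $(u,v)=(c-1,c)$, completes the basis.

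Hence, on any component, $u_i\le v_i$ unless $f_i=\sigma_*$. It follows that either $D^+\ge D^-$, or
\begin{equation}\label{move}
\sigma_*\in V_Y,\quad c\in D^-,\quad c-1\notin D^-\quad\text{and}\quad D^+\ge (D^-\setminus\{c\})\cup\{c-1\}.
\end{equation}

At a cut in $A_j$, let $\Bbbk'$ and $\Bbbk''$ be the algebraic closures in $\CC$ of $\Qb(t_1,\dots,t_j)$ and $\Qb(t_{j+1},\dots,t_g)$. We regard $\lambda$ as a point of projective space, and let $\tau'$ and $\tau''$ be its transcendence degrees over these two fields. Define
$$\mu=\min\{|S|-\tau',\ \tau''+2\}.$$
Both degrees are at most $|S|-2$, so $2\le\mu\le|S|$.

\begin{lemma}\label{cross}
Every nonzero relation on $Y$ has $e^+\ge e^-$. If $e^+=e^-=e$, the following hold.
\begin{enumerate}
\item[(i)] If $Y$ is elliptic, then $\xi$ is algebraic over $\Qb(t,\lambda^-)$ and over $\Qb(t,\lambda^+)$.
\item[(ii)] If $Y$ is special, $e\ne2c-1$ and $\{c-1,e-c+1\}\notin S^+$, then $t$ is algebraic over $\Qb(\lambda^-)$.
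\item[(iii)] We have $\mu^+\ge\mu^-$. The inequality is strict if $Y$ is special, $e\neq2c-1$ and $\{c,e-c\}\notin S^-$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $e^+<e^-$, every product in $q_Y$ has $\sigma_*$ as a factor, and such a tensor is not a relation. So let $e^\pm=e$. For rational $Y$ we have $\lambda^+=\lambda^-$, and there is nothing to prove.

Let $Y$ be elliptic. Unless $Y$ is special with $e=2c-1$, the relation is a combination of the products $\sigma_a\cdot\sigma_{e-a}$. These multiply to sections of one line bundle of degree $2$. Write $t=2\theta$ and $m_a=|2a-e|$. After translation by $\xi+e\theta$, the pencil of this bundle is given by the Weierstrass function. The divisor of $\sigma_a\sigma_{e-a}$ is the fibre over $\wp(m_a\theta)$, and $P^-$ lies over $\zeta=\wp(\xi+e\theta)$. Different pairs give different fibres, because $t$ is not torsion.

Normalize the $\sigma_a$ to have leading coefficient $1$ at $P^-$. If none of the fibres that occur contains $P^-$, the relation amounts to $\sum\lambda^-_a=0$ together with
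\begin{equation}\label{wp}
\sum\frac{\lambda^-_a}{\wp(m_a\theta)-\zeta}=0\ \text{ if }\zeta\ne\infty,\qquad \sum\lambda^-_a\,\wp(m_a\theta)=0\ \text{ if }\zeta=\infty .
\end{equation}
For nonspecial $Y$, either $\zeta=\infty$ or \eqref{wp} is a nontrivial equation for $\zeta$. This and reflection prove (i), which is clear for special $Y$.

Now let $Y$ be special with $e\ne2c-1$. Let $A$ and $B$ be the coefficients of $\sigma_*\cdot\sigma_{e-c}$ and $\sigma_*\cdot\sigma_{e-c+1}$. The first appears only in $\lambda^-$, the second appears only in $\lambda^+$, and all other coefficients appear in both.

Suppose $B=0$. Then \eqref{wp} holds with $\zeta=\wp(m_{c-1}\theta)$, and $m_a\neq m_{c-1}$ on $S^-$. Let $M$ be the largest $m_a$ on $S^-$, and regard the left side of \eqref{wp} as a function of $\theta$. At a torsion point of exact order $M+m_{c-1}$, the term with $m_a=M$ has a pole and no other term does. So the function is not zero, and (ii) follows. By reflection, $A=0$ implies that $t$ is algebraic over $\Qb(\lambda^+)$.

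In all cases, $\lambda^-$ and $\lambda^+$ are algebraic over each other once $t$ is adjoined. This follows from (i), since the relation determines $B$ from $\lambda^-$ and $A$ from $\lambda^+$. For $e=2c-1$ the relation involves $\sigma_*\cdot\sigma_{**}$, which appears on both sides, and $\sigma_*\cdot\sigma_*$, which appears on neither. Hence $\tau'$ does not increase across $Y$, and $\tau''$ does not decrease. If $Y$ is not special or $e=2c-1$, then $S^+=S^-$ and (iii) follows.

In the remaining case, writing $[\,\cdot\,]$ for the indicator of a condition, we have
$$|S^+|=|S^-|-[A\ne0]+[B\neq0],\qquad (\tau')^+\le(\tau')^--[B=0],\qquad(\tau'')^+\ge(\tau'')^-+[A=0].$$
Therefore $\mu^+\ge\mu^-+[A=0]$.
\end{proof}

At the first cut, the levels $0$ and $1$ have at most one pair, so $e\ge2$. By reflection, $e\le2\chi-4$ at the last cut. Thus all levels lie in $[2,2\chi-4]$, and $K=0$ if $\chi\le2$. From now on $\chi\ge3$.

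\subsection{A counting function}
For $D=\{d_0<d_1<\cdots\}$, let $\#_x(D)$ be the number of unordered pairs in $D$ with sum $x$, and put
$$\delta(D,x)=\sum_{y\le x}\#_y(D)+\sum_i(d_i-i)-x-2 .$$
An \emph{elementary move} $D\to D'$ replaces some $a\in D$ by $a+1\notin D$. At most one pair passes from sum $\le x$ to sum $>x$ under such a move, and
\begin{equation}\label{elem}
\delta(D',x)-\delta(D,x)=[\,x-a\notin D\cup D'\,].
\end{equation}
Every inequality $D\le D'$ is realized by a sequence of elementary moves. For $|D|=N$, a direct computation gives
$$\delta(D,x)+\delta(D^*,2\chi-3-x)=\alpha-1 .$$

The function $\delta$ decreases in $x$ wherever $D+D$ has a gap, and we need to avoid this. The infinite set
$$\widehat D=\{\min(d_i,i)\mid0\le i<N\}\cup\{N,N+1,\dots\}$$
contains $D$, and $\delta(\widehat D,x)$ is a finite sum. Define
$$\Delta(D,x)=\begin{cases}\delta(\widehat D,x)&\text{if }x\le\chi-2,\\ \alpha-1-\delta(\widehat{D^*},2\chi-3-x)&\text{if }x\ge\chi-1.\end{cases}$$
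Then $\Delta$ satisfies the same reflection identity as $\delta$. We also put
$$h_x(D)=\Delta(D,x)-\Delta(D,x-1)+1,\qquad \omega_x=\chi-|x-\chi+1|,\qquad \eta_x=\lceil\omega_x/2\rceil .$$
Note that $\eta_x\ge2$ for $2\le x\le2\chi-4$.

\begin{lemma}\label{Delta}
\begin{enumerate}
\item[(i)] If $D_\infty\le D\le D_0$, then $\Delta(D,x)=\delta(D,x)$. Moreover, $\Delta(D,1)=-1$ for $D\ge D_0$, and $\Delta(D,2\chi-4)=\alpha$ for $D\le D_\infty$.
\item[(ii)] An elementary move $D\to D'$ raises $\Delta(\cdot,x)$ by $0$ or $1$, and by $0$ if $x-a\in D\cup D'$.
\item[(iii)] For $2\le x\le2\chi-4$ we have $h_x(D)\ge\max\{\#_x(D),\eta_x\}$.
\item[(iv)] If $\chi\ge4$ and a move $D\to D'$ raises $\Delta(\cdot,\chi-2)$, then $h_{\chi-2}(D')>\eta_{\chi-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $D_\infty\le D\le D_0$, a pair in $\widehat D$ that is not in $D$ has sum at least $\chi$. So $\delta(\widehat D,x)=\delta(D,x)$ for $x\le\chi-1$. For $D\ge D_0$, the set $\widehat D$ consists of all nonnegative integers. Together with reflection, these remarks give (i).

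An elementary move either leaves $\widehat D$ unchanged or acts on it by the same move. So (ii) follows from \eqref{elem} and reflection.

For (iii), take $M\gg0$. The interval $(x-M,M)$ has $2M-x-1$ elements. It contains exactly $M$ elements of $\widehat D$, and exactly $M$ elements of $x-\widehat D$. Hence the number of \emph{ordered} pairs in $\widehat D$ with sum $x$ is
\begin{equation}\label{holes}
x+1+\#\{a\mid a\notin\widehat D\text{ and }x-a\notin\widehat D\}.
\end{equation}
For $x\le\chi-2$ we have $h_x(D)=\#_x(\widehat D)$, so (iii) holds there, and by reflection it holds for $x\ge\chi$.

For $x=\chi-1$, let $\widetilde D$ be obtained by moving each $d_i$ to the nearest point of $[i-s,i]$. By \eqref{elem} and the first paragraph,
$$\delta(\widehat D,\chi-1)\le\delta(\widetilde D,\chi-1)=\alpha-1-\delta(\widetilde D^*,\chi-2)\le\Delta(D,\chi-1).$$
Thus $h_{\chi-1}(D)\ge\#_{\chi-1}(\widehat D)$, and we conclude as before.

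In (iv), the integers $a$ and $\chi-2-a$ are distinct and lie outside $\widehat{D'}$. Now apply \eqref{holes}.
\end{proof}

\begin{proposition}\label{mono}
For $0\ne q\in K$, the number
$$\Phi=\Delta(D,e-1)+\mu-1$$
is nonnegative and does not decrease from left to right. More precisely, at the first cut $\Phi\ge\sum_{2\le x<e}(h_x(D)-1)$. At a component with $e^+>e^-=e$ we have
\begin{equation}\label{jump}
\Phi^+-\Phi^-\ge \big(h_e(D^-)-|S^-|\big)+\varepsilon+\sum_{e<x<e^+}\big(h_x(D^+)-1\big),
\end{equation}
where $\varepsilon=1+\Delta(D^+,e)-\Delta(D^-,e)\ge0$.
\end{proposition}

\begin{proof}
The bound at the first cut follows from $\Delta(D,1)=-1$ and $\mu\ge2$. By \eqref{move} and Lemma \ref{Delta}(ii), each $\Delta(\cdot,x)$ drops by at most one across a component. So $\varepsilon\ge0$, and \eqref{jump} follows from $\mu^+\ge2$ and $\mu^-\le|S^-|$. All its terms are nonnegative by Lemma \ref{Delta}(iii).

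Suppose that $e^+=e^-=e$. If $\Delta(\cdot,e-1)$ does not drop, we use $\mu^+\ge\mu^-$. If it drops, then \eqref{move} holds and $e-c\notin D^-\cup\{c-1\}$. Lemma \ref{cross}(iii) then gives $\mu^+>\mu^-$.
\end{proof}

\section{Quadrics of Bounded Rank for an Arbitrary Line Bundle}

\subsection{The proof of Theorem \ref{fixed}(a)}
A leading term of level $x$ and rank at most $k$ has at most $b_x$ pairs, where $b_x=\lceil k/2\rceil$ for even $x$ and $b_x=\lfloor k/2\rfloor$ for odd $x$. For $2\le x\le2\chi-4$, put
$$\gamma_x=\max\{0,\eta_x-b_x\}=\max\{0,\lceil(\omega_x-k)/2\rceil\}.$$
For $k<\chi$, the positive values of $\omega_x-k$ are $\chi-k$, taken once, and $1,\dots,\chi-k-1$, each taken twice. Hence $\sum\gamma_x=\alpha-\beta_k$, and this also holds for $k\ge\chi$. By Lemma \ref{Delta}(iii),
\begin{equation}\label{toll}
\gamma_x\le h_x(D)-1,\qquad \gamma_x\le h_x(D)-|S|
\end{equation}
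for every such leading term of level $x$.

Let $D$ be the set of exponents at the last cut. For $q\in\Sigma_k(C,L)$, let $e$ and $S$ be the degree and the support of the top homogeneous part of its expansion at $p_\infty$. At cuts close to $p_\infty$, the level of $q$ is $e$ and its support is contained in $S$. Define
$$w(q)=\Delta(D,e-1)+|S|-1-\sum_{x<e}\gamma_x .$$
By Proposition \ref{mono} and \eqref{toll}, the number $\Phi$ gains at least $\gamma_x$ when the level passes $x$. Hence $w(q)\ge0$. In the other direction, \eqref{toll} gives
\begin{equation}\label{upper}
w(q)\le\Delta(D,e)-\sum_{x\le e}\gamma_x .
\end{equation}
The right side of \eqref{upper} is nondecreasing in $e$, and equals $\beta_k$ at $e=2\chi-4$.

Let $\Sigma\subset\Sigma_k(C,L)$ be closed and irreducible of positive dimension, with generic data $(e,S)$. Cut it by the hyperplane on which one coefficient indexed by $S$ vanishes. On each component of the section, either the support is smaller or the level is lower. In both cases $w$ drops by at least one; in the second case we use \eqref{upper} and $|S|\ge2$. Repeating this until we reach a point gives
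\begin{equation}\label{descent}
\dim\Sigma\le w(q)\le\beta_k\qquad\text{for general }q\in\Sigma .
\end{equation}
This proves (a).

\subsection{The proof of Theorem \ref{fixed}(b)}
Let $4\le k\le\chi$, and choose $p_\infty$ so that $D=D_\infty$.

Suppose first that $s\ge1$. We repeat the proof of (a) with $\gamma_{\chi-2}$ increased by one, to $\eta_{\chi-2}+1-b_{\chi-2}$. The first inequality of \eqref{toll} survives, because $b_{\chi-2}\ge2$. The second survives at the last cut, because $h_{\chi-2}(D_\infty)=\eta_{\chi-2}+1$. Its only other use is at a jump out of the level $\chi-2$. There Lemma \ref{Delta}(iv) gives $h_{\chi-2}(D^-)+\varepsilon\ge\eta_{\chi-2}+1$, so \eqref{jump} still provides the required gain. We obtain $\dim\Sigma_k(C,L)\le\beta_k-1$.

Suppose now that $s=0$ and $\dim\Sigma_k(C,L)=\beta_k$. Here $\beta_k=\alpha_k\ge2$. After $\beta_k-1$ hyperplane sections as above, we reach a curve whose general point has $w\le1$. Since $\Delta(D,3)=1$ and $\gamma_2=\gamma_3=0$, any level $e\ge4$ gives $w\ge2$. So there are two independent relations of level at most $3$, and hence one of level $2$ and one of level $3$.

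Let $f_0,\dots,f_3$ be sections with exponents $0,\dots,3$ at $p_\infty$. The two relations show that $f_3/f_0$ is a cubic polynomial in $\varphi=f_1/f_0$. These sections belong to $L(-(\chi-4)p_\infty)$, so $3\deg\varphi\le g+3$. On a general curve $\deg\varphi\ge g/2+1$, and therefore $g=0$. This proves (b).

\subsection{Three conditions at a point}
A relation $q$ is a symmetric section of $L\boxtimes L$ that vanishes on the diagonal, and hence vanishes there doubly. Removing twice the diagonal leaves an effective divisor $\Gamma_q$ on the symmetric square $C_2$. This divisor determines $L$ and $[q]$.

\begin{lemma}\label{pointed}
Let $(C,p)$ be general, let $\chi\ge4$ and $k,N\ge5$, and let $L$ be arbitrary. The locus of $q\in\Sigma_k(C,L)$ with $\Gamma_q$ singular at $2p$ is empty or has dimension at most $\beta_k-3$.
\end{lemma}

\begin{proof}
Take $p=p_\infty$. If $z$ is a local parameter at $p$, then $z_1+z_2$ and $z_1z_2$ are coordinates on $C_2$. The condition says that $q$ is a multiple of $(z_1^2-z_2^2)^2$ up to terms of order at least $5$. So either $e\le2\chi-7$, or $e=2\chi-6$ and $|S|=2$.

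We have $\gamma_x=0$ for $x\ge2\chi-6$, and $\Delta(D,2\chi-7)\le\delta(D_\infty,2\chi-7)=\alpha-4$. Hence $w(q)\le\beta_k-3$, and \eqref{descent} applies.
\end{proof}

\section{The Case of Equality}

In this section we prove Theorem \ref{fixed}(c). Assume that
$$\chi<N\le2\chi-3\qquad\text{and}\qquad m:=\dim K=\alpha+1 .$$
Then $\chi\ge4$ and $m\ge2\chi-5$. We show that $g=Ns$. Choose $p_0$ and $p_\infty$ unramified. At a cut, call the level $x$ \emph{occupied} if $K_x\neq0$.

\subsection{The graded pieces}

\begin{lemma}\label{pieces}
The following hold at every cut.
\begin{enumerate}
\item[(i)] We have $\dim K_{\le x}=\min\{m,\max\{0,\Delta(D,x)+1\}\}$. The occupied levels are consecutive, and there are at least two of them.
\item[(ii)] Let $x$ be occupied with $\Delta(D,x)\le\alpha$; the inequality is automatic if $x$ is not the highest occupied level. Then $\#_x(D)=h_x(D)$, and any $\dim K_x$ of the coordinates $\lambda_a$ are independent on $K_x$. The elements of minimal support have $\tau'=0$ and $\tau''=|S|-2$, and $K_x$ is defined over $\Bbbk'$.

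If instead $x$ is occupied and not the lowest occupied level, the same holds with the two fields exchanged.
\item[(iii)] We have $\Delta(D,x)=\delta(D,x)$ for every occupied $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $e$ be the lowest occupied level. Some nonzero element of $K_e$ has $|S|\le h_e(D)-\dim K_e+1$. For this element, $\Phi\ge0$ gives $\dim K_e\le\Delta(D,e)+1$. Also $\dim K_x\le h_x(D)-1$ for every $x$. Hence, using reflection for the second inequality,
$$\dim K_{\le x}\le\max\{0,\Delta(D,x)+1\},\qquad \dim K_{>x}\le\max\{0,\alpha-\Delta(D,x)\}.$$
The two dimensions add up to $\alpha+1$, which gives the formula. The occupied levels are consecutive because $h_x\ge2$. There are at least two because $\dim K_x\le\lceil N/2\rceil-1\le\chi-2<m$.

(ii) Put $m_0=\max\{2,1-\Delta(D,x-1)\}$. By (i), $\dim K_x=h_x(D)+1-m_0$. By Proposition \ref{mono}, every nonzero element of $K_x$ has $|S|\ge\mu\ge m_0$. On the other hand, we can make any $\dim K_x-1$ of the $\#_x(D)\le h_x(D)$ coordinates vanish.

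This forces $\#_x(D)=h_x(D)$ and the independence of the coordinates. It also shows that the elements of minimal support have $|S|=\mu=m_0$, so that $\tau'=0$ and $\tau''=|S|-2$. These elements span $K_x$. The last assertion follows by reflection.

(iii) At the last cut, take $q$ whose leading term has minimal support in the lowest piece. It has $\Phi=0$ there, and hence everywhere. By \eqref{jump}, its level only jumps by one at a time.

When no level is skipped, the proof of Proposition \ref{mono} applies with $\delta$ and $\#_x$ in place of $\Delta$ and $h_x$. So $\delta(D,e-1)+\mu-1$ is nondecreasing. It agrees with $\Phi$ at both ends, and therefore vanishes identically. Thus $\Delta(D,e-1)=\delta(D,e-1)$ at each cut, where $e$ is the occupied level of $q$. By (ii), $\Delta$ and $\delta$ have the same increment at every occupied level.
\end{proof}

\subsection{The components}
For a component $Y$, choose a basis $q_1,\dots,q_m$ of $K_Y$ adapted to both filtrations, with levels $e_l^-\le e_l^+$.

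\begin{lemma}\label{special}
Every $Y=E_j$ is special, and $\sigma_*\in V_Y$.
\end{lemma}

\begin{proof}
Otherwise $u_i\le v_i$ for all $i$, so $D^+\ge D^-$. By Lemma \ref{pieces}(i), no $q_l$ changes level. The highest piece on the right contains an element defined over the algebraic closure of $\Qb(t_{j+1},\dots,t_g)$. By Lemma \ref{cross}(i), the point $\xi$ is then defined over the field $\Bbbk''$ of the left cut.

Take $\lambda$ of minimal support in the lowest piece on the left. It comes from a relation $\sum\lambda_a\sigma_a\sigma_{e-a}=0$ that does not involve $\sigma_*$. The products in this sum are pairwise nonproportional, so $\lambda$ satisfies two independent linear equations over $\Bbbk''$. Hence $\tau''\le|S|-3$, contradicting Lemma \ref{pieces}(ii).
\end{proof}

We say that the basis section $f_i$ \emph{rises} if $v_i>u_i$.

\begin{lemma}\label{rise}
If $m\ge4$, then no section rises on any component $Y$.
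\end{lemma}

\begin{proof}
\emph{Step I: the choice of a level.} Some level $x$ has $\dim K^-_x\ge2$. Indeed, otherwise four consecutive levels are occupied. One of the two middle ones is even and lies in $[4,2\chi-6]$, and its piece has dimension $h_x-1\ge2$.

We may assume $K^+_{>x}\ne0$. For if $K^+_{>x}=0$, then $\dim K_x^+\ge2$ and $K^-_{<x}\ne0$, and we reflect. By Lemma \ref{pieces}(i),
$$1\le\Delta(D^-,x)\le\Delta(D^+,x)+1\le\alpha .$$
Let $j_0$ count the $q_l$ with $e^-_l=x<e_l^+$, and let $j_1$ count those with $e_l^-<x<e_l^+$. Then
$$j_0+j_1=\Delta(D^-,x)-\Delta(D^+,x)\le1 .$$
In particular $x$ is occupied on both sides, and $x+1$ is occupied on the right.

Consider three sets of unordered pairs $\{i,j\}$:
\begin{gather*}
Z=\{u_i+u_j=x<v_i+v_j\},\qquad J=\{u_i+u_j<x<v_i+v_j\},\\
B=\{v_i+v_j\le x<u_i+u_j\}.
\end{gather*}
Let $R$ be the sum of $v_i-u_i$ over the rising sections. Put $\epsilon=1$ if $Y$ is elliptic and $\epsilon=0$ otherwise. By Lemma \ref{pieces}(iii) and Lemma \ref{special},
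\begin{equation}\label{count}
j_0+j_1=\delta(D^-,x)-\delta(D^+,x)=|Z|+|J|-|B|-R+\epsilon .
\end{equation}

\emph{Step II: $j_0\ge|Z|+\epsilon-|B|$.} The left leading terms of the $q_l$ with $e^\pm_l=x$ span a subspace $W\subset K_x^-$ of codimension $j_0$. It lies in the subspace $W_0$ on which the coordinates indexed by $Z$ vanish. Since $j_0<\dim K^-_x$, Lemma \ref{pieces}(ii) shows that $W_0$ has codimension $|Z|$. It remains to exclude $W=W_0$ when $Y$ is elliptic and $B=\emptyset$.

In that situation $x\ne2c-2,2c-1$, since otherwise $\sigma_*\cdot\sigma_*$ would give an element of $B$. The space $W=W_0$ is nonzero and defined over $\Bbbk'$, and $t$ is transcendental over $\Bbbk'$. Let $0\neq\lambda\in W$ be defined over $\Bbbk'$. By Lemma \ref{cross}(ii), its relation contains a product $\sigma_*\cdot f_i$ with $v_i=x-c+1$. Since $B=\emptyset$, we have $u_i=x-c$. So the coordinate of the pair $\{c,x-c\}$ is nonzero at every such $\lambda$.

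It follows that $\dim W=1$. Hence $j_0=1$, and $\delta(D^+,x)<\delta(D^-,x)$. By \eqref{move} and \eqref{elem}, neither $c-1$ nor $x-c+1$ lies in $D^-$. Now lower $c$ to $c-1$ in $D^-$, and then raise $x-c$ to $x-c+1$. The resulting set is $\le D^+$. The first move lowers $\delta(\cdot,x)$ by one, and by \eqref{elem} the second raises it by one. So $\delta(D^+,x)\ge\delta(D^-,x)$, a contradiction.

Combining Step II with \eqref{count}, we obtain $j_1\le|J|-R$.

\emph{Step III: $|J|\le R$.} Consider an ordered pair $(i,j)$ representing an element of $J$.

$\bullet$ If $v_i+u_j>x$, then $x-v_i<u_j<x-u_i$. So $f_i$ rises, and for given $i$ there are at most $v_i-u_i-1$ choices of $j$.

$\bullet$ If $v_i+u_j\le x$, then $x-v_j<v_i\le x-u_j$. So $f_j$ rises, and for given $j$ there are at most $v_j-u_j$ choices of $i$.

\noindent Moreover, $\{i,i\}\in J$ only if $f_i$ rises. The number of ordered pairs plus the number of diagonal pairs is $2|J|$, so $2|J|\le2R$.

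Therefore $j_1=0$ and $|J|=R$. Suppose that some $f_j$ rises. Equality in the second bullet gives a pair $\{i,j\}\in J$ with $v_i+v_j=x+1$. By Lemma \ref{pieces}(ii), its coordinate does not vanish on $K^+_{x+1}$. So $f_i\cdot f_j$ occurs in some $q_l$ with $e_l^+=x+1$. Then $e^-_l\le u_i+u_j<x$, which contradicts $j_1=0$.
\end{proof}

\subsection{The proof of Theorem \ref{fixed}(c)}
Suppose $m\ge4$. By Lemmas \ref{special} and \ref{rise}, the sum of the elements of $D$ drops by exactly one across each $E_j$, and is constant elsewhere. Its total drop from $D_0$ to $D_\infty$ is $Ns$. Hence $g=Ns$.

The only case with $m<4$ is $(N,\chi,m)=(5,4,3)$. Suppose that $g\ge6$ here. By part (a), $L$ has no base point $p$, since $L(-p)$ would have $\chi=3$ and $N=5$. The map given by $L$ is birational onto its image. Otherwise it factors through $\PP^1$, as $C$ is general, and the Gieseker--Petri theorem makes $L$ nonspecial.

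So we have a curve of degree $g+3\ge9$ on three independent quadrics in $\PP^4$. By B\'ezout's theorem, it lies on an irreducible nondegenerate surface contained in all three. Such a surface has degree $3$. Its ideal is generated by the $2\times2$ minors of a $2\times3$ matrix of linear forms, so all quadrics containing it have rank at most $4$. Then $\dim\Sigma_4(C,L)=2=\beta_4$, contradicting part (b). \qed

\begin{remark}\label{open}
For $N=2\chi-2$ we have $m=N/2-1$, so a single level can carry all of $K$. Step III above needs a second occupied level. This is why we do not obtain irreducibility when $2(d-g)=r+1$.
\end{remark}

\section{Induction on the Genus}

We fix $n\ge5$ and $\chi$, and write $\I(C)$ for $\I^r_d(C)$. If $n\ge2\chi-1$, then either $\chi\le2$, or $\alpha_N\le\alpha_n<0$ for all $N\ge n$. In both cases $\I(C)$ is empty by Theorem \ref{fixed}. So assume $n\le2\chi-2$, which implies $\chi\ge4$.

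\subsection{The fibres over the Jacobian}

\begin{proposition}\label{fibres}
Every fibre of $\I(C)\to\Pic^d(C)$ has dimension at most $\alpha_n$. The inequality is strict if $g\ge1$, $\rho\ge1$ and $n\le2\chi-3$.
\end{proposition}

\begin{proof}
Let $h^0(C,L)=N=\chi+s\ge n$. A quadric of rank $k$ lies in $\Sym^2V$ exactly when $V$ contains a certain $k$-dimensional subspace. So the part of the fibre over $L$ where the rank is $k$, with $3\le k\le n$, has dimension $\dim\Sigma_k(C,L)+(n-k)(N-n)$ at most. One computes
\begin{equation}\label{defect}
\alpha_n-\beta_k-(n-k)(N-n)=\begin{cases}\frac12(s-n+k)(s-n+k-1)&\text{if }k\le\chi,\\[2pt] \sum_{i=n}^{N-1}(i-n+k-\chi)&\text{if }k>\chi.\end{cases}
\end{equation}
This is nonnegative, so Theorem \ref{fixed}(a) gives the first assertion.

For strictness there are three cases. If $k=3$, then $L$ contains twice a pencil, so $s=0$ by the Gieseker--Petri theorem, and \eqref{defect} is positive. If $4\le k\le\chi$, we use Theorem \ref{fixed}(b). If $k>\chi$, then either $N>n$ and \eqref{defect} is positive, or $N=n$ and Theorem \ref{fixed}(c) applies.
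\end{proof}

\subsection{The boundary of the compactified Jacobian}
Let $g\ge1$. Take a very general curve $C'$ of genus $g-1$ with very general points $y_1,y_2$, and glue these two points. Choose a smoothing over $\CC[[\pi]]$ with regular total space, whose geometric generic fibre $C$ is a generic curve.

Let $\overline P$ be the relative compactified Jacobian of torsion-free sheaves of rank one and Euler characteristic $\chi$. We use its standard description \cite{AK,OS,Faltings}. It is regular and projective over $\CC[[\pi]]$. The sheaves that are not locally free are the direct images of line bundles on $C'$, and they form a subscheme $\partial\cong\Pic^{d-1}(C')$. Near $\partial$ there are \'etale local coordinates with
$$\pi=w_1w_2\qquad\text{and}\qquad\partial=\{w_1=w_2=0\}.$$
The rest of the special fibre is a $\mathbb G_m$-torsor over $\Pic^d(C')$, whose class is $\pm(y_1-y_2)$.

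\begin{lemma}\label{meets}
Let $X$ be projective over $\overline P$, and let $Z$ be an irreducible closed subvariety of its geometric generic fibre. If $Z\to\Pic^d(C)$ is not constant, then the closure of $Z$ meets the preimage of $\partial$, in dimension at least $\dim Z-1$.
\end{lemma}

\begin{proof}
We take the closure after a finite base change over which $Z$ is defined. Its image in the special fibre of $\overline P$ contains a complete curve. Suppose that this curve misses $\partial$, and let $T$ be its normalization. Then $T\to\Pic^d(C')$ is not constant, and the torsor becomes trivial on $T$. So $y_1-y_2$ lies in the kernel of a nonzero homomorphism $\Pic^0(C')\to\Pic^0(T)$. This is impossible, because $\Pic^0(C')$ is simple and $y_1-y_2$ is not torsion. The dimension bound holds because $\partial$ is locally defined by two equations.
\end{proof}

We extend $\I(C)$ over $\overline P$, much as in \cite{FJP13}. Let $\mathcal L$ be a universal sheaf. For a line bundle $L'$ on $C'$, the symmetric square of its direct image is the direct sum of the direct image of $L'^2$ and the skyscraper $L'_{y_1}\otimes L'_{y_2}$. So $\Sym^2\mathcal L$ has constant Hilbert polynomial, and is flat over $\overline P$. Its fibres have no $H^1$, since $d\ge g+3$. Its direct image is therefore locally free of rank $2d+1-g$, and commutes with base change.

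Define $\overline\I$ by the usual equations of $G^r_d$ in a Grassmann bundle over $\overline P$, and then by the vanishing of $q$ in this direct image. Counting equations, $\overline\I$ has dimension at least $\alpha_n+1$ at every closed point. The scheme-theoretic preimage of $\partial$ is
\begin{equation}\label{H}
H_y=\{(\ell,[q])\in\I(C')\mid q(y_1,y_2)=0\},\qquad y=y_1+y_2 .
\end{equation}
Passing from $C$ to $C'$ lowers $g$, $d$ and $\rho$ by one, and preserves $\chi$ and $\alpha_n$. No $q$ vanishes identically on $C'\times C'$. Hence a general $H_y$ contains no subvariety fixed in advance.

Let $\cS(C)$ be the image of $\I(C)$ under the map that forgets $V$ and keeps $(L,[q])$. It is projective, and it extends over $\overline P$ as the image of $\overline\I$. To see this, regard $q$ as a tensor in the sections of a sufficiently positive twist of $\mathcal L$. For $p\in C$, let $\cS_p(C)\subset\cS(C)$ be the closed subset where $\Gamma_q$ is singular at $2p$.

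\begin{proposition}\label{dim}
For general $(C,p)$ we have $\dim\I(C)\le\alpha_n$. The set $\cS_p(C)$ is empty or has dimension at most $\alpha_n-3$.
\end{proposition}

\begin{proof}
For components lying over a single line bundle, these bounds are Proposition \ref{fibres} and Lemma \ref{pointed}, since $\beta_n\le\alpha_n$ when $N\ge n$. This covers $g=0$.

Let $Z$ be any other component, and let $p$ specialize to a general point of $C'$. By Lemma \ref{meets} and \eqref{H}, the number $\dim Z-1$ is at most the dimension of the nonempty divisor cut by $H_y$ on $\I(C')$, respectively on $\cS_p(C')$. We conclude by induction on $g$.
\end{proof}

\subsection{Irreducibility of the boundary}

\begin{lemma}\label{bertini}
Suppose that $\alpha_n\ge2$, and that $\I(C')$ is irreducible, generically smooth, and generically injective onto $\cS(C')$. Then, for general $y$, the scheme $H_y$ is irreducible and generically smooth of dimension $\alpha_n-1$.
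\end{lemma}

\begin{proof}
Let $X$ be the normalization of $\cS(C')$. It has a dense open subset in common with $\I(C')$, and on either side this subset meets every component of a general $H_y$. So we may work with the algebraic family of Cartier divisors $H_y$ on $X$.

Every curve in $X$ meets the general $H_y$. Otherwise the divisors $\Gamma_q$ along that curve would be supported on one fixed curve of $C'_2$. They would then be constant, whereas $\Gamma_q$ determines $(L,[q])$. Consequently, $k$ general divisors of the family meet any $k$-dimensional subvariety in a nonempty finite set. By the Nakai--Moishezon criterion, $H_y$ is ample.

The locus of points of $X$ with $\Gamma_q$ singular at $y$ has codimension at least $3$ for general $y$. This follows from Proposition \ref{dim}, by specializing $y$ to $2p$. The intersection of $H_y$ with the singular locus of $X$ also has codimension at least $3$. Away from these two loci, the total space of the family is smooth, because either partial derivative in $y$ that is nonzero makes it so. By generic smoothness, a general $H_y$ is smooth outside a subset of codimension at least $3$ in $X$.

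Now cut $X$ down to a general complete intersection surface. It meets $H_y$ in a smooth curve. This curve is ample, hence connected, hence irreducible. So $H_y$ is irreducible and generically smooth.
\end{proof}

\subsection{The proof of Theorem \ref{incidence}}
Pure dimension follows from Proposition \ref{dim} and the lower bound on all components. Nonemptiness for $n=2\chi-2$ is Theorem \ref{lian}. When $\rho=0$ it is clear in any case, since $\dim\ker\nu(\ell)\ge\alpha_n+1$.

Let $n\le2\chi-3$, so that $\alpha_n\ge2$. We prove by induction on $g$ the following statement:
\begin{center}
$(*)$\quad $\I(C)$ is irreducible and generically smooth,\\ and at its general point either $h^0(C,L)=n$ or $q$ has rank $n$.
\end{center}
The last property implies that $\I(C)\to\cS(C)$ is generically injective.

\emph{Base case for $n>\chi$.} We start at $\rho=1$. Then $G^r_d(C)$ is a smooth irreducible curve of complete series. We have $\dim\ker\nu(\ell)\ge\alpha_n$ by counting, and $\dim\ker\nu(\ell)\le\alpha_n$ by Theorem \ref{fixed}(c). So $\I(C)$ is a projective bundle over this curve.

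\emph{Base case for $n\le\chi$.} We start at $g=0$. The scheme $\I(\PP^1)$ is nonempty, since $V$ may contain $1,z,z^2$. The locus where $q$ has rank less than $n$ has dimension less than $\alpha_n$, by \eqref{defect}. The locus where $\ell$ has a base point has dimension at most $\alpha_n-(n-2)+1$, by Proposition \ref{fibres} in degree $d-1$.

So the complement of these two loci is dense. It is the free quotient by $\operatorname{Aut}(Q)$ of the scheme of nondegenerate maps $\PP^1\to Q$ of degree $d$, where $Q\subset\PP^r$ is a smooth quadric. That scheme is smooth and irreducible, because $Q$ is homogeneous of Picard rank one \cite{KP}.

\emph{The inductive step.} Suppose that $(*)$ holds for $C'$. By Lemma \ref{bertini}, $H_y$ is irreducible. Let $o$ be a general point of it. The local ring of $\overline\I$ at $o$ has dimension at least $\alpha_n+1$, and its quotient by $(w_1,w_2)$ is regular of dimension $\alpha_n-1$. So the local ring is regular, and $w_1,w_2$ are part of a regular system of parameters.

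After a base change $\pi=\pi_1^b$, the local equation becomes $w_1w_2=\pi_1^b$. This is normal, and smooth where $\pi_1\neq0$. Hence exactly one component of $\I(C)$ has $o$ in its closure, and this component is generically smooth. It inherits the last property in $(*)$ from $o$, by semicontinuity.

Let $Z$ be any component of $\I(C)$. It has dimension $\alpha_n$, so by Proposition \ref{fibres} it is not contracted in $\Pic^d(C)$. By Lemma \ref{meets}, its closure meets $H_y$ in dimension $\alpha_n-1$. The closure therefore contains all of $H_y$, and in particular $o$. So $Z$ is the component found above, and $(*)$ holds for $C$.

Finally, Theorem \ref{lian} provides a point of $\I(C)$ whose quadric is smooth. By irreducibility, the general quadric is smooth. \qed

\subsection{The proof of Theorem \ref{main}}
In the injective range, $Q^r_d(C)$ is the image of $\I^r_d(C)$, and each of its components has dimension at least $\alpha_n$. The first two items now follow from Theorem \ref{incidence}. In particular, the determinantal scheme $Q^r_d(C)$ has the expected codimension, so it is Cohen--Macaulay.

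Let $2(d-g)\ge r+2$, that is, $n\le2\chi-3$. The injective range has $\rho\ge\alpha_n+1$, so $\I^r_d(C)$ is irreducible, and hence so is $Q^r_d(C)$. The two schemes have the same dimension, so $\ker\nu(\ell)$ is one-dimensional at the general point. Over the open set where this holds, $\I^r_d(C)\to Q^r_d(C)$ is an isomorphism. Thus $Q^r_d(C)$ is generically smooth and Cohen--Macaulay, and therefore reduced. Its general member lies on a unique quadric, which is smooth by Theorem \ref{incidence}. \qed

\section{Annex with a Table for $4\le r\le8$}

The table lists $\dim Q^r_d(C)$ in the injective range, for $\rho\ge0$. Every nonempty entry is irreducible, except possibly those marked with a star.
\[
\begin{tabular}{|c|c|c|c|c|c|}
\hline
$d-g$ & $\le2$ & $3$ & $4$ & $5$ & $6$\\ \hline
$r=4$ & empty & $2$ & $5$ & $8$ & $11$\\ \hline
$r=5$ & empty & $1^*$ & $5$ & $9$ & $13$\\ \hline
$r=6$ & empty & empty & $4$ & $9$ & $14$\\ \hline
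$r=7$ & empty & empty & $2^*$ & $8$ & $14$\\ \hline
$r=8$ & empty & empty & empty & $6$ & $13$\\ \hline
\end{tabular}
\]

\end{document}
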